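\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Pf}{Pf}
\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\sgn}{sgn}

\title[Pfaffian Inequality and Total Curvature]{A Sharp Pfaffian Inequality and the Total Curvature of Even-Dimensional Space Forms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the sharp pointwise bound for the Chern--Gauss--Bonnet integrand in terms of the norm of the curvature, in dimension $6$ and in all sufficiently large even dimensions.
It follows that, in these dimensions, metrics of constant curvature are the absolute minimizers of $\int|\Rm|^{n/2}$ on spherical and hyperbolic space forms, and that there are no other minimizers.
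The same bound gives a sharp topological lower bound for the conformally invariant energy of a metric connection on a bundle of rank $n$.
\end{abstract}

\maketitle

\section{Introduction}\label{introduction}
The total curvature
$$\mathcal{R}(g):=\int_M|\Rm|^{\frac n2}\,dV_g,\qquad |\Rm|^2=\sum_{i,j,k,l}R_{ijkl}^2,$$
of a closed Riemannian manifold $(M^n,g)$ is invariant under scaling.
It is one of the basic functionals in the search for a best metric on $M$; see Berger \cite[Chapter 11]{Ber03}.
The first problem about it is whether a metric of constant curvature is an absolute minimizer.
For odd-dimensional spheres with $n\geq3$ the answer is negative, because they collapse with bounded curvature along the Hopf fibers.
For $n=2$ and $n=4$ it is positive by the Chern--Gauss--Bonnet formula (cf. \cite{Bes87}).
In higher dimensions, Maity \cite{Mai14} proved that spherical and hyperbolic space forms are strict local minimizers.
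For hyperbolic manifolds, global minimality is a consequence of Schoen's conjecture on scalar curvature and volume \cite{Sch89}.
For spheres the scalar curvature gives no information, since they carry scalar-flat metrics when $n\geq3$.
To our knowledge, the global problem has not been solved in any even dimension $n\geq6$.

Let $n=2m$, and let $N=m(n-1)$ be the dimension of $\Lambda^2\R^n$.
For a linear operator $F$ on $\Lambda^2\R^n$, write $F_{ij,kl}$ for its entries in the orthonormal basis $\{e_i\wedge e_j\}_{i<j}$, extended skew-symmetrically in both pairs of indices.
We denote the Frobenius norm by $\|F\|$ and define the Pfaffian of $F$ by
$$\Pf(F):=\frac1{4^mm!}\sum_{\sigma,\pi\in\mathfrak{S}_n}\sgn(\sigma\pi)\prod_{r=1}^mF_{\sigma(2r-1)\sigma(2r),\,\pi(2r-1)\pi(2r)}.$$
If $F$ is the curvature operator of $g$, then $(2\pi)^{-m}\Pf(F)$ is the Chern--Gauss--Bonnet integrand.
Hence the problem has a positive answer in dimension $n$ if the identity maximizes $|\Pf(F)|/\|F\|^m$.
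For diagonal $F$ the Pfaffian is a hafnian, and this Hadamard-type inequality is known from the work of Roos \cite{Roo19}, which extends an inequality of Carlen--Lieb--Loss \cite{CLL06} for permanents.
In general, however, the eigenvectors of a curvature operator are not decomposable.
Our main result covers arbitrary operators.

\begin{thm}\label{Alg}
There is an integer $n_0\geq8$ with the following property.
Suppose $n=2m$, and either $n=6$ or $n\geq n_0$.
Then every linear operator $F$ on $\Lambda^2\R^n$ satisfies
\begin{equation}\label{Algineq}
|\Pf(F)|\leq(n-1)!!\left(\frac{\|F\|^2}{N}\right)^{\frac m2}.
\end{equation}
Equality occurs exactly when $F=\lambda\Lambda^2U$ for some $\lambda\in\R$ and $U\in\operatorname{O}(n)$, where $\Lambda^2U(v\wedge w):=Uv\wedge Uw$.
\end{thm}

By integration we obtain the following two results, in which $\omega_n$ is the volume of the unit sphere $\mathbf{S}^n$.

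\begin{thm}\label{Bundle}
Let $n$ be as in Theorem \ref{Alg}.
Let $E$ be an oriented Euclidean vector bundle of rank $n$, with Euler number $\chi(E)$, over a closed oriented Riemannian manifold $M^n$.
Then the curvature $F:\Lambda^2TM\to\Lambda^2E$ of any metric connection on $E$ satisfies
$$\int_M\|F\|^{\frac n2}\,dV_g\geq\frac12N^{\frac n4}\omega_n|\chi(E)|.$$
The Levi-Civita connection of a space form attains this bound.
\end{thm}

\begin{thm}\label{Geo}
Let $n$ be as in Theorem \ref{Alg}.
Then every closed connected Riemannian manifold $(M^n,g)$ satisfies
\begin{equation}\label{Geoineq}
\mathcal{R}(g)\geq\frac12\big(2n(n-1)\big)^{\frac n4}\omega_n|\chi(M)|,
\end{equation}
with equality if and only if $g$ has constant sectional curvature.
In particular, if $M$ admits a metric of constant curvature, then the absolute minimizers of $\mathcal{R}$ on $M$ are exactly the metrics of constant curvature.
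\end{thm}

Thus the minimization problem for space forms is settled in all but finitely many even dimensions.
We have not computed $n_0$, and our proof does not cover the even dimensions $8\leq n<n_0$.

Our setup is analogous to the method of Ge--Tang \cite{GT08} for the DDVV inequality, in the form used by Ge--Tao--Zhou \cite{GTZ24} for austere submanifolds.
They diagonalize a positive semi-definite operator on a space of matrices, which turns a curvature quantity into the form $\sum x_\alpha x_\beta\|[Q_\alpha,Q_\beta]\|^2$ in its eigenvalues, and then study the Lagrange conditions at a maximum point.
Here the exterior product plays the role of the commutator, in the form $\sum x_{\alpha_1}\cdots x_{\alpha_m}|Q_{\alpha_1}\wedge\cdots\wedge Q_{\alpha_m}|^2$.
The reduction to positive operators resembles Lieb's spin reflection positivity \cite{Lie89}.
For $n=6$, one Lagrange condition finishes the proof.

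For large $n$, we write this form as the mean absolute determinant of a Gaussian matrix, in the spirit of the Godsil--Gutman formula for matchings \cite{GG81}.
We estimate the mean by the resolvent technique of Haagerup--Thorbj{\o}rnsen \cite{HT05}.
The role of a small covariance in such estimates was identified by Bandeira--Boedihardjo--van Handel \cite{BBH23}, and the determinant of the centered free model was computed by Mai--Speicher \cite{MS24}.
Our covariance need not be small, so we need a bound that is uniform in an arbitrary deterministic shift (Lemma \ref{lemdet}).
It forces a maximum point to be close to the identity, where an expansion that is uniform in $n$ (Lemma \ref{lemloc}) applies.

Section \ref{sec2} contains the proofs of Theorems \ref{Alg} and \ref{Bundle} and of the inequality \eqref{Geoineq}.
Section \ref{sec3} gives two examples that show the limits of these results.
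In Section \ref{sec4} we prove a rigidity theorem (Theorem \ref{Rigid}), which yields the equality case of Theorem \ref{Geo}.

\section{Pfaffian Inequality and Total Curvature Inequality}\label{sec2}
\subsection{Preparatory lemmas}\label{sec2.1}
For an operator $B$ on a space of dimension $d$, put $\tau(B):=\frac1d\tr B$ and $\|B\|_\tau:=\|B\|/\sqrt d$, and let $\|B\|_\infty$ be the operator norm.
The letter $C$ denotes positive absolute constants, which may change from line to line.
The symbols $\zeta_\alpha$ denote independent standard complex Gaussian variables, so $\E|\zeta_\alpha|^2=1$.
We set
$$h(F):=\frac{\Pf(F)}{(n-1)!!}.$$
Then $h(I)=1$, and \eqref{Algineq} reads $|h(F)|\leq\|F\|_\tau^m$.

The definition of $\Pf$ also applies to operators on $\Lambda^2\C^n$.
We write $|\cdot|$ for the standard norm of the exterior algebra, and identify $Q\in\Lambda^2\C^n$ with a skew-symmetric matrix, so that $\|Q\|^2=2|Q|^2$.
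Let $P\otimes Q$ be the operator with entries $P_{ij}\overline{Q_{kl}}$.
For any finite sum $F=\sum_\alpha x_\alpha P_\alpha\otimes Q_\alpha$, the definition gives
\begin{equation}\label{form}
\Pf(F)=\frac1{m!}\sum_{\alpha_1,\ldots,\alpha_m}x_{\alpha_1}\cdots x_{\alpha_m}
\langle P_{\alpha_1}\wedge\cdots\wedge P_{\alpha_m},Q_{\alpha_1}\wedge\cdots\wedge Q_{\alpha_m}\rangle.
\end{equation}
In particular, $0\leq F\leq F'$ implies $0\leq\Pf(F)\leq\Pf(F')$, and
\begin{equation}\label{invar}
\Pf(\Lambda^2S\cdot F\cdot\Lambda^2T)=\det S\,\det T\,\Pf(F).
\end{equation}
Applying the Cauchy--Schwarz inequality to \eqref{form} for a singular value decomposition of $F$, we get
\begin{equation}\label{CS}
|\Pf(F)|^2\leq\Pf\big((FF^*)^{\frac12}\big)\Pf\big((F^*F)^{\frac12}\big).
\end{equation}

For a self-adjoint operator $F=\sum_\alpha x_\alpha Q_\alpha\otimes Q_\alpha$, put $p_0(F):=1$ and
$$p_j(F):=\frac1{j!}\sum_{\alpha_1,\ldots,\alpha_j}x_{\alpha_1}\cdots x_{\alpha_j}|Q_{\alpha_1}\wedge\cdots\wedge Q_{\alpha_j}|^2.$$
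This is the sum of the Pfaffians of the compressions of $F$ to the coordinate subspaces of dimension $2j$.
The remaining $n-2j$ indices have $(n-2j-1)!!$ perfect matchings, where $(-1)!!=1$.
Hence \eqref{form} gives
\begin{equation}\label{expand}
\Pf(F+tI)=\sum_{j=0}^m(n-2j-1)!!\,t^{m-j}p_j(F).
\end{equation}
If all $x_\alpha\geq0$, consider the random skew-symmetric matrix $X=\sum_\alpha\sqrt{x_\alpha}\,\zeta_\alpha Q_\alpha$.
Since $|X^{\wedge m}/m!|^2=|\det X|$, Wick's formula shows that
\begin{equation}\label{gauss}
\Pf(F)=\E|\det X|.
\end{equation}

Finally, for a real symmetric operator $F=\sum_\alpha x_\alpha Q_\alpha\otimes Q_\alpha$ and a real symmetric $n\times n$ matrix $Y$, define
$$\Phi_F(Y):=\frac1{n-1}\sum_\alpha x_\alpha Q_\alpha YQ_\alpha^t,\qquad D(F):=\Phi_F(I).$$
Thus $(n-1)\Phi_F(Y)_{ik}=\sum_{j,l}F_{ij,kl}Y_{jl}$, and $\Ric(F):=(n-1)D(F)$ is the Ricci contraction.
The map $\Phi_F$ is self-adjoint, $\tau(D(F))=\tau(F)$, and $F\geq0$ implies $D(F)\geq0$.
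Moreover, for symmetric $T$,
\begin{equation}\label{Phi}
\begin{gathered}
\Phi_I(Y)=\frac{(\tr Y)I-Y}{n-1},\qquad\|\Phi_F(Y)\|_\tau\leq2\|F\|_\tau\|Y\|_\tau,\\
D(\Lambda^2T\cdot F\cdot\Lambda^2T)=T\Phi_F(T^2)T.
\end{gathered}
\end{equation}
The operator $\widehat Y(v\wedge w):=Yv\wedge w+v\wedge Yw$ satisfies
\begin{equation}\label{hat}
\tr(\widehat YF)=\tr(Y\Ric(F)),\qquad\Ric(\widehat Y)=(n-2)Y+(\tr Y)I.
\end{equation}

We begin with a rough bound that holds in every dimension.

\begin{lem}\label{lemrough}
Let $j\geq1$ be an integer.
\begin{itemize}
\item[(1)] If all $x_\alpha\geq0$, then $\E\big(\sum_\alpha x_\alpha|\zeta_\alpha|^2\big)^j\leq\big(\sum_\alpha x_\alpha+j\max_\alpha x_\alpha\big)^j$.
\item[(2)] Every Hermitian operator $H$ on $\Lambda^2\C^{2j}$ satisfies $|\Pf(H)|\leq(3\|H\|)^j$.
\end{itemize}
\end{lem}
\begin{proof}
Put $t=\sum x_\alpha$ and $x=\max x_\alpha$.
By Wick's formula, the expectation in (1) is a sum over $\mathfrak S_j$ in which a cycle of length $k$ contributes the factor $\sum x_\alpha^k\leq tx^{k-1}$.
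So it is at most $t(t+x)\cdots(t+(j-1)x)$.

In (2) we may assume $H\geq0$ by \eqref{CS}.
Its eigenvalues satisfy $t\leq2j\|H\|$ and $x\leq\|H\|$.
The arithmetic-geometric mean inequality gives $|\det X|\leq(|X|^2/j)^j$, so the claim follows from \eqref{gauss} and (1).
\end{proof}

\begin{lem}\label{lemloc}
There is an absolute constant $c>0$ such that, for every even $n$ and every symmetric operator $G$ on $\Lambda^2\R^n$ with $\tr G=0$ and $\|G\|_\tau\leq c$,
$$h(I+G)\leq\exp\big(C\|G\|_\tau^2+Cn\|D(G)\|_\tau^2\big).$$
\end{lem}
\begin{proof}
Put $\rho=\Ric(G)$ and fix $2\leq j\leq m$.
Let $Z$ be an $n\times2j$ matrix with independent standard complex Gaussian entries, and let $G_Z:=\Lambda^2Z^*\cdot G\cdot\Lambda^2Z$.
The maximal minors of $Z$ are orthogonal in $L^2$ and have second moment $(2j)!$.
Hence, by \eqref{form} and Lemma \ref{lemrough}(2),
\begin{equation}\label{pj}
(2j)!\,|p_j(G)|=|\E\Pf(G_Z)|\leq3^j\,\E\|G_Z\|^j.
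\end{equation}
The entries of $G_Z$ are
$$(G_Z)_{ab,cd}=\sum_{p,q,r,s}G_{pq,rs}\overline{Z_{pa}}\,\overline{Z_{qb}}\,Z_{rc}Z_{sd}.$$
Since $\tr\rho=2\tr G=0$, the decomposition into Wick products is $G_Z=G^{(4)}+\widehat Y$.
Here $G^{(4)}$ is the same sum with the monomials Wick ordered, and $Y=Z^*\rho Z$ is already Wick ordered.

We use the standard decoupling of Gaussian chaos.
For $d=2$ or $4$, write $Z=d^{-1/2}(Z_1+\cdots+Z_d)$ with independent copies $Z_r$.
Conditional expectation maps a Wick product to the Wick product of the conditional expectations (see \cite[Chapter 4]{Jan97}).
Thus $G^{(4)}$ and $Y$ are $d^{d/2}$ times the conditional expectations, given $Z$, of the corresponding sums whose $d$ factors come from $Z_1,\ldots,Z_d$ respectively.
By Lemma \ref{lemrough}(1), any vectors $v_1,\ldots,v_n$ of a Hilbert space satisfy
$$\E\Big(\sum_{a=1}^{2j}\Big\|\sum_{p=1}^nZ_{pa}v_p\Big\|^2\Big)^j\leq\Big(3j\sum_{p=1}^n\|v_p\|^2\Big)^j.$$
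Applying this to $Z_1,\ldots,Z_d$ in turn and using Jensen's inequality, we find that the $L^{2j}$-norms of $\|G^{(4)}\|$ and $\|Y\|$ are at most $Cj^2\|G\|$ and $Cj\|\rho\|$.
Also $\|\widehat Y\|\leq C\sqrt j\,\|Y\|$ and $(2j)!\geq(2j/e)^{2j}$.
So \eqref{pj} yields
$$|p_j(G)|\leq C^j\big(\|G\|+j^{-\frac12}\|\rho\|\big)^j\leq(Cn)^j\Big(\|G\|_\tau+\sqrt{n/j}\,\|D(G)\|_\tau\Big)^j.$$

Now $p_1(G)=0$ and $(n-1)(n-3)\cdots(n-2j+1)\geq(m/e)^j$.
By \eqref{expand},
$$h(I+G)\leq1+\sum_{j\geq2}(C\|G\|_\tau)^j+\sum_{j\geq2}s^jj^{-\frac j2},\qquad s:=C\sqrt n\,\|D(G)\|_\tau.$$
The first sum is at most $C\|G\|_\tau^2$ if $c$ is small.
In the second sum, the term $j=2k$ is at most $s^{2k}/k!$, and the term $j=2k+1$ is at most $(s^{2k}+s^{2k+2})/(2(k+1)!)$.
Hence this sum is at most $2(e^{s^2}-1)\leq e^{2s^2}-1$, and the lemma follows.
\end{proof}

The next lemma gains a factor $e^{-1}$ over the bound given by the covariance alone.

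\begin{lem}\label{lemdet}
For any $\delta,L>0$ there is $\sigma>0$, independent of $n$, with the following property.
Let $W=\sum_\alpha\zeta_\alpha W_\alpha$, where the complex $n\times n$ matrices $W_\alpha$ satisfy
$$\sum_\alpha W_\alpha W_\alpha^*\leq I,\qquad\sum_\alpha W_\alpha^*W_\alpha\leq LI,\qquad\sum_\alpha|\tr(W_\alpha^*B)|^2\leq\sigma^2\|B\|^2$$
for all matrices $B$.
Then for every complex $n\times n$ matrix $A$,
$$\E|\det(W+A)|\leq e^{\delta n}\det\big(e^{-1}I+AA^*\big)^{\frac12}.$$
\end{lem}
\begin{proof}
We use three standard facts about functions $f$ of $\zeta=(\zeta_\alpha)$.
The first is integration by parts, $\E[\zeta_\alpha f]=\E[\partial f/\partial\bar\zeta_\alpha]$, together with its conjugate.
The other two are the Gaussian Poincar\'e and concentration inequalities \cite[Chapters 3 and 5]{BLM13}: if $f$ is real and $|\nabla f|\leq b$, then $\operatorname{Var}f\leq b^2$ and $\E e^f\leq e^{\E f+b^2}$.

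For $y\geq0$, let $\gamma=\gamma(y)$ be the positive root of $\gamma(y+\gamma)=1$.
Then $\int_0^y\gamma=-\log\gamma+\frac12(1-\gamma^2)$, and $y\gamma\to1$ as $y\to\infty$.
So we can fix $0<y_0<y_1$, depending only on $\delta$, such that
\begin{equation}\label{ell}
\frac{y_1^2+1}{\ell(y_1)^2}\leq e^{\delta-1},\qquad\text{where}\ \ell(y):=\exp\int_{y_0}^y\gamma.
\end{equation}
Below, $y\in[y_0,y_1]$ and $\lambda>0$.
The symbol $O(\sigma^2)$ denotes a number, or a matrix measured in $\|\cdot\|_\tau$, that is bounded by $\sigma^2$ times a constant depending only on $\delta$ and $L$.

Put $Y=W+\lambda A$ and
$$R=y(y^2+YY^*)^{-1},\qquad R'=y(y^2+Y^*Y)^{-1},\qquad J=Y^*(y^2+YY^*)^{-1}.$$
These three matrices have operator norm at most $1/y$.
They satisfy $JY=I-yR'$, $R'Y^*=yJ$, $\tr R=\tr R'$, and
\begin{equation}\label{deriv}
\begin{gathered}
dR=-R\,dY\,J-J^*dY^*R,\qquad dR'=-J\,dY\,R'-R'dY^*J^*,\\
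dJ=R'dY^*R-J\,dY\,J.
\end{gathered}
\end{equation}
Let $\Psi(B)=\sum W_\alpha BW_\alpha^*$, with adjoint $\Psi^*(B)=\sum W_\alpha^*BW_\alpha$.
As operators on matrices, both have squared Frobenius norm
$$\sum_{\alpha,\beta}|\tr(W_\alpha^*W_\beta)|^2\leq\sigma^2\sum_\beta\|W_\beta\|^2\leq\sigma^2n.$$
By \eqref{deriv} and the Poincar\'e inequality, the variances of $\tr(BR)$ and $\tr(BR')$ are at most $C\sigma^2y^{-4}\|B\|^2$.
We let $B$ run through the images of an orthonormal basis under $\Psi$ and $\Psi^*$ respectively, and obtain
\begin{equation}\label{var}
\E\|\Psi^*(R-\E R)\|_\tau^2+\E\|\Psi(R'-\E R')\|_\tau^2\leq C\sigma^4y^{-4}.
\end{equation}

Set $H=\E R'$, $K=\E J$, $S=\Psi^*(\E R)$ and $u=\tau(H)$.
The hypotheses give
$$0\leq S\leq\frac LyI,\qquad\tau(S)=\tau\big(\E R\cdot\Psi(I)\big)\leq u.$$
Integration by parts gives $\E[JW]=\E[R'\Psi^*(R)]$ and $\E[R'W^*]=-\E[J\Psi(R')]$.
Taking expectations in $JY=I-yR'$ and $R'Y^*=yJ$ and using \eqref{var}, we get
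\begin{align}
I&=H(y+S)+\lambda KA+O(\sigma^2),\label{SD1}\\
\lambda HA^*&=K(y+\Psi(H))+O(\sigma^2).\label{SD2}
\end{align}
Multiply \eqref{SD1} by $H$ on the right and insert the adjoint of \eqref{SD2}.
This eliminates $A$:
\begin{equation}\label{SD3}
H=H(y+S)H+K(y+\Psi(H))K^*+O(\sigma^2).
\end{equation}

Let $\mu_i>0$ be the eigenvalues of $H$, let $s_i\in[0,L/y]$ be the diagonal entries of $S$ in an eigenbasis of $H$, and put $z_i=\mu_i(y+s_i)$.
The second term on the right of \eqref{SD3} is positive semi-definite.
So the diagonal entries of \eqref{SD3}, multiplied by $y+s_i$, give $z_i^2\leq z_i+\epsilon_i$, where $\epsilon_i\geq0$ and $\frac1n\sum\epsilon_i=O(\sigma^2)$.
Hence $z_i\leq1+\epsilon_i$.
From $(s_i-\gamma)^2\geq0$ we have
$$(y+2\gamma)\mu_is_i\leq\gamma^2\mu_i+s_iz_i.$$
Averaging over $i$ and using $\tau(S)\leq u$ and $\gamma^2+1=\gamma(y+2\gamma)$, we find $\tau(HS)\leq\gamma u+O(\sigma^2)$.
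Put $v=\operatorname{Re}\tau(\lambda KA)$.
Then the trace of \eqref{SD1} gives $1\leq(y+\gamma)u+v+O(\sigma^2)$, that is,
\begin{equation}\label{HJ}
u+\gamma v\geq\gamma+O(\sigma^2).
\end{equation}

Consider $\psi(y,\lambda):=\frac1n\E\log\det(y^2+YY^*)$.
We have $\partial_y\psi=2u$ and $\lambda\partial_\lambda\psi=2v$.
Therefore \eqref{HJ} says that $\frac{d}{dy}\psi(y,\ell(y))\geq2\gamma+O(\sigma^2)$.
We integrate from $y_0$ to $y_1$, and use the concavity of $\log\det$, the bound $\E YY^*\leq I+\lambda^2AA^*$ and \eqref{ell}:
$$\begin{aligned}
\psi(y_0,1)&\leq\psi(y_1,\ell(y_1))-2\log\ell(y_1)+O(\sigma^2)\\
&\leq\frac1n\log\det\big(e^{-1}I+AA^*\big)+\delta+O(\sigma^2).
\end{aligned}$$
Finally, take $y=y_0$, $\lambda=1$ and $f=\frac12\log\det(y_0^2+YY^*)$.
Then $df=\operatorname{Re}\tr(J\,dY)$, so $|\nabla f|^2\leq\sigma^2n/y_0^2$.
By the concentration inequality,
$$\E|\det Y|\leq\E e^f\leq\exp\Big(\frac n2\big(\psi(y_0,1)+O(\sigma^2)\big)\Big).$$
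The lemma follows by taking $\sigma$ small.
\end{proof}

\subsection{Proof of Theorem \ref{Alg}}\label{sec2.2}
Consider the maximum of $|h|$ over all real operators with $\|F\|_\tau=1$.
By \eqref{CS}, it is attained at a positive semi-definite operator.
Let
$$F=\sum_{\alpha=1}^Nx_\alpha Q_\alpha\otimes Q_\alpha,\qquad x_1\geq\cdots\geq x_N\geq0,\qquad\sum_{\alpha=1}^Nx_\alpha^2=N,$$
be any such maximum point, where $\{Q_\alpha\}$ is an orthonormal basis of $\Lambda^2\R^n$.
Then $h(F)\geq1$, and we have to show that $F=I$.
Write $a=\tau(F)$ and $D=D(F)$.
Note that $\|F-I\|_\tau^2=2(1-a)$.

We need two first-order conditions.
Differentiating $\Pf(F+tI)/\|F+tI\|_\tau^m$ at $t=0$ and using \eqref{expand}, we obtain
\begin{equation}\label{Lag1}
p_{m-1}(F)=ma\Pf(F).
\end{equation}
Next, let $Y$ be symmetric and traceless.
By \eqref{invar}, the Pfaffian is constant along the curve $\Lambda^2e^{tY}\cdot F$, so the norm has a minimum at $t=0$.
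Thus $\tr(\widehat YF^2)=0$, and \eqref{hat} gives $D(F^2)=I$.
Since $0\leq F\leq\frac12(I+F^2)$, it follows that
\begin{equation}\label{Lag2}
0\leq D\leq I.
\end{equation}
The conclusion $F=I$, and with it \eqref{Algineq}, follows from three claims.
\begin{itemize}
\item[\textbf{(a)}] If $n=6$, then $a=1$.
\item[\textbf{(b)}] Along any sequence of such maximum points with $n\to\infty$, we have $a\to1$.
\item[\textbf{(c)}] There are absolute constants $\varepsilon_0>0$ and $n_1$ such that $n\geq n_1$ and $\|F-I\|_\tau\leq\varepsilon_0$ imply $F=I$.
\end{itemize}

\textbf{Proof of (a)}.
Real $2$-vectors satisfy
$$|P\wedge Q|^2=|P|^2|Q|^2+\langle P,Q\rangle^2-\tr(PP^tQQ^t).$$
Here $N=15$ and $\tr\Ric(F)=30a$, so
$$2p_2(F)=(\tr F)^2+\|F\|^2-\|\Ric(F)\|^2\leq225a^2+15-\frac{(30a)^2}6=75a^2+15.$$
By \eqref{Lag1}, we also have $2p_2(F)=90a\,h(F)\geq90a$.
Hence $(5a-1)(a-1)\geq0$.
Since $F\geq0$, we have $\tr F\geq\|F\|$, that is, $a\geq1/\sqrt{15}>1/5$.
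As $a\leq1$, we conclude that $a=1$. \hfill$\Box$

\textbf{Proof of (b)}.
Put $b=x_1/(n-1)$.
The Cauchy--Schwarz inequality gives $(Na-x_1)^2\leq N(N-x_1^2)$, and hence $a^2+2b^2\leq1+o(1)$.
Passing to a subsequence, we may assume that $(a,b)\to(a_*,b_*)$ with $a_*^2+2b_*^2\leq1$.
We must show that $a_*=1$.

Split the Gaussian matrix in \eqref{gauss} as $X/\sqrt{n-1}=W+A$, where $W$ contains the terms with $x_\alpha\leq n^{3/4}$.
The matrix $A$ is independent of $W$ and contains the first $r$ terms, where $r\leq Nn^{-3/2}\leq\sqrt n$.
Moreover,
$$\tau(AA^*)\leq\frac{b\,\Gamma}m,\qquad\text{where}\ \Gamma:=\sum_{\alpha=1}^r|\zeta_\alpha|^2.$$
Fix $\theta\in(0,1)$ and put $T=(D+\theta I)^{-1/2}$.
Note that $\E WW^*=\E W^*W\leq D\leq I$ by \eqref{Lag2}.
Therefore $TW$ satisfies the hypotheses of Lemma \ref{lemdet} with
$$L=\frac1\theta,\qquad\sigma^2=\frac{2n^{3/4}}{\theta(n-1)}\longrightarrow0.$$
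We apply the lemma to $TW+TA$, conditionally on $A$.
Uniformly in $A$, this gives
$$\E\big[|\det(W+A)|\,\big|\,A\big]\leq e^{o(n)}\det\Big(\frac{D+\theta I}e+AA^*\Big)^{\frac12}\leq e^{o(n)}\Big(\frac{a+\theta}e+\frac{b\,\Gamma}m\Big)^m.$$
By Stirling's formula, $(n-1)^m/(n-1)!!=e^{m+o(n)}$.
Also $\E e^{(1-\theta)\Gamma}=\theta^{-r}=e^{o(n)}$.
Thus \eqref{gauss} yields
$$1\leq h(F)\leq e^{o(n)}\,\E\Big(a+\theta+\frac{eb\,\Gamma}m\Big)^m\leq e^{o(n)}\Big(\sup_{s\geq0}\,(a+\theta+ebs)e^{-(1-\theta)s}\Big)^m.$$
Taking $m$-th roots and letting first $n\to\infty$ and then $\theta\to0$, we arrive at
\begin{equation}\label{rate}
1\leq\sup_{s\geq0}\,(a_*+eb_*s)e^{-s}.
\end{equation}
Suppose $a_*<eb_*$.
Since $e^t\leq1+(e-1)t$ on $[0,1]$, the supremum is then
$$b_*\exp\Big(\frac{a_*}{eb_*}\Big)\leq b_*+(1-e^{-1})a_*\leq\Big(\frac12+(1-e^{-1})^2\Big)^{\frac12}<1,$$
which contradicts \eqref{rate}.
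So $a_*\geq eb_*$, the supremum equals $a_*$, and $a_*=1$. \hfill$\Box$

\textbf{Proof of (c)}.
Put $\varepsilon=\|F-I\|_\tau$, so that $a=1-\varepsilon^2/2$.
Lemma \ref{lemloc} is useful only when the Ricci contraction is very nearly scalar.
We arrange this by enlarging $F$ slightly and then using \eqref{invar}.

Let $S=\frac14(I-D)$, $F_1=F+\widehat S$ and $D_1=D(F_1)$.
By \eqref{Lag2} we have $S\geq0$, so $h(F)\leq h(F_1)$.
From \eqref{Phi}, \eqref{hat} and \eqref{Lag2},
$$\frac18I\leq D_1\leq2I,\qquad\tau(D_1)=1-\frac{\varepsilon^2}4,\qquad\|F_1-I\|_\tau+\|D_1-I\|_\tau\leq C\varepsilon.$$
The matrix $Y=D_1^{-1}-I=(I-D_1)+(I-D_1)^2D_1^{-1}$ therefore satisfies $\|Y\|_\tau\leq C\varepsilon$ and $|\tau(Y)|\leq C\varepsilon^2$.
Writing $\Phi_{F_1}=\Phi_I+\Phi_{F_1-I}$ and using \eqref{Phi}, we get
$$\|\Phi_{F_1}(Y)\|_\tau\leq C\eta,\qquad\text{where}\ \eta:=\varepsilon^2+\frac\varepsilon n.$$

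Now put $T=D_1^{-1/2}$ and $F_2=\Lambda^2T\cdot F_1\cdot\Lambda^2T$.
Since $\|T\|_\infty\leq C$ and $\|T-I\|_\tau\leq C\varepsilon$, we have $\|F_2-I\|_\tau\leq C\varepsilon$.
By \eqref{Phi},
$$D(F_2)=T\Phi_{F_1}(I+Y)T=I+T\Phi_{F_1}(Y)T.$$
Hence $\|D(F_2)-I\|_\tau\leq C\eta$.
Since $\Phi_{F_1}$ is self-adjoint,
$$a_2:=\tau(F_2)=1+\tau(YD_1)+\tau\big(Y\Phi_{F_1}(Y)\big)\leq1+\frac{\varepsilon^2}4+C\varepsilon\eta.$$
For small $\varepsilon$ we can thus write $F_2=a_2(I+G)$ with $\tr G=0$, $\|G\|_\tau\leq C\varepsilon$ and $\|D(G)\|_\tau\leq C\eta$.
By \eqref{invar},
$$h(F_1)=a_2^m\,h(I+G)\det D_1,\qquad\det D_1\leq\tau(D_1)^n\leq e^{-m\varepsilon^2/2}.$$
Lemma \ref{lemloc} now gives
$$0\leq\log h(F)\leq-\frac{m\varepsilon^2}4+C\big(m\varepsilon\eta+\varepsilon^2+m\eta^2\big)\leq-m\varepsilon^2\Big(\frac14-C\varepsilon-\frac Cm\Big).$$
If $\varepsilon_0$ is small and $n_1$ is large, this forces $\varepsilon=0$. \hfill$\Box$

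\smallskip
It remains to determine the equality case.
The operators $\lambda\Lambda^2U$ give equality by \eqref{invar}.
Conversely, suppose $|h(F)|=\|F\|_\tau=1$.
By \eqref{CS}, the operator $(F^tF)^{1/2}$ is a maximum point and so equals $I$.
Thus $F$ is orthogonal, and equality holds in the Cauchy--Schwarz inequality that led to \eqref{CS}.
This means that
$$FX_1\wedge\cdots\wedge FX_m=\pm X_1\wedge\cdots\wedge X_m$$
for all $2$-vectors $X_r$, with a fixed sign.
It follows that $X\wedge X=0$ implies $FX\wedge FX=0$, so $F$ preserves decomposability.

A linear space of decomposable $2$-vectors of dimension greater than $3$ lies in $u\wedge\R^n$ for some vector $u$.
Since $n-1>3$, there are pairwise non-parallel unit vectors $u_i$ with $F(e_i\wedge\R^n)=u_i\wedge\R^n$.
Then $F(e_i\wedge e_j)=c_{ij}\,u_i\wedge u_j$ with $c_{ij}=c_{ji}\neq0$.
The orthogonality of $F$ gives $\langle u_j,u_k\rangle=\langle u_i,u_j\rangle\langle u_i,u_k\rangle$ for distinct $i,j,k$.
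So the number $t=\max_{j\neq k}|\langle u_j,u_k\rangle|<1$ satisfies $t\leq t^2$.
Hence the $u_i$ are orthonormal and $c_{ij}=\pm1$.

After changing the signs of $u_2,\ldots,u_n$, we may assume that all $c_{1j}=1$.
For distinct $j,k,l>1$, the image of $(e_1+e_j)\wedge(e_k+e_l)$ is decomposable, which gives $c_{jk}=c_{jl}$.
So the $c_{jk}$ with $j,k>1$ have a common value $\lambda=\pm1$.
Replacing $u_1$ by $\lambda u_1$ and setting $Ue_i=u_i$, we obtain $F=\lambda\Lambda^2U$.
This proves Theorem \ref{Alg}.

\subsection{Total curvature inequality}\label{sec2.3}
Let $E$ and $F$ be as in Theorem \ref{Bundle}.
Oriented orthonormal bases of $T_pM$ and $E_p$ identify $F_p$ with an operator on $\Lambda^2\R^n$, whose Pfaffian does not depend on the bases by \eqref{invar}.
We choose the sign of the curvature so that $F=I$ on $T\mathbf S^n$.
The Chern--Gauss--Bonnet formula \cite[Appendix C]{MS74} then reads
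\begin{equation}\label{CGB}
\chi(E)=\frac1{(2\pi)^m}\int_M\Pf(F)\,dV_g=\frac2{\omega_n}\int_Mh(F)\,dV_g.
\end{equation}
Theorem \ref{Bundle} follows from \eqref{Algineq} and \eqref{CGB}.

For the Levi-Civita connection we have $|\Rm|^2=4\|F\|^2$ and $\chi(TM)=\chi(M)$.
This proves \eqref{Geoineq}, after passing to the orientation cover if necessary.
Metrics of constant curvature give equality.
Conversely, equality in \eqref{Geoineq} forces equality in \eqref{Algineq} at every point, and then $g$ has constant curvature by Theorem \ref{Rigid} below.

\section{Examples}\label{sec3}
\subsection{Operators of rank one}
Let $Q=m^{-1/2}\sum_{i=1}^me_{2i-1}\wedge e_{2i}$ and $F=\sqrt N\,Q\otimes Q$.
Then $\|F\|_\tau=1$, and \eqref{form} gives
$$\Pf(F)=N^{\frac m2}\frac{m!}{m^m},\qquad\lim_{m\to\infty}h(F)^{\frac1m}=\frac1{\sqrt2}.$$
This limit is the supremum in \eqref{rate} for $(a_*,b_*)=(0,1/\sqrt2)$, so the large eigenvalues in the proof of (b) cannot be neglected.
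For $1\leq p<2$, the normalized Schatten norm $\tau(F^p)^{1/p}=N^{1/2-1/p}$ tends to $0$.
Hence, for any fixed $p<2$, Theorem \ref{Alg} fails in large dimensions if $\|F\|_\tau$ is replaced by this smaller norm.

\subsection{A hypersurface of revolution}
Consider the hypersurface
$$\{(t,\cosh t\cdot\theta):t\in\R,\ \theta\in\mathbf S^{n-1}\}\subset\R^{n+1}.$$
Its principal curvatures are $-\mu,\mu,\ldots,\mu$, where $\mu=\cosh^{-2}t$.
Its curvature operator is therefore $\mu^2\Lambda^2U$ with $U=\operatorname{diag}(-1,1,\ldots,1)$.
So a complete manifold can attain equality in \eqref{Algineq} everywhere without having constant curvature.

\section{Codazzi Equation and Rigidity Theorem}\label{sec4}
\subsection{Codazzi equation}
The following fact goes back to Thomas \cite{Tho36}. We include the short proof.

\begin{lem}\label{Codazzi}
Let $n\geq4$, and suppose that the curvature operator of $(M^n,g)$ is $\pm\Lambda^2B$ for a smooth invertible symmetric endomorphism field $B$.
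Then $(\nabla_XB)Y=(\nabla_YB)X$.
\end{lem}
\begin{proof}
For a local orthonormal frame $\{e_i\}$, the forms $\beta_i=\langle Be_i,\cdot\rangle$ are a coframe, and the curvature forms are $\pm\beta_i\wedge\beta_j$.
Put $\gamma_i=\langle d^\nabla B,e_i\rangle$.
The second Bianchi identity says that $\gamma_i\wedge\beta_j=\beta_i\wedge\gamma_j$.
Thus $\gamma_i\wedge\beta_i\wedge\beta_j=0$ for all $j$, so $\gamma_i\wedge\beta_i=0$ and
$$\gamma_i=\sum_{k\neq i}t_{ik}\,\beta_k\wedge\beta_i.$$
Substituting back, we get $t_{ik}+t_{jk}=0$ for distinct $i,j,k$.
Since $n\geq4$, all $t_{ik}$ vanish.
\end{proof}

\subsection{Rigidity theorem}
\begin{thm}\label{Rigid}
Let $(M^n,g)$ be closed and connected, with $n\geq4$.
Suppose that at every point the curvature operator has the form $\lambda\Lambda^2U$ with $\lambda\in\R$ and $U$ orthogonal.
Then $g$ has constant sectional curvature.
\end{thm}
\begin{proof}
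We may assume that $g$ is not flat.
Let $\Omega$ be a component of the set where $\Rm\neq0$.
On $\Omega$, the first Bianchi identity says that the cyclic sum of $(\langle Ue_j,e_k\rangle-\langle Ue_k,e_j\rangle)Ue_i$ vanishes.
Hence $U$ is symmetric, with eigenspaces $E_\pm$ for the eigenvalues $\pm1$.

The homomorphism $U\mapsto\Lambda^2U$ on $\operatorname{O}(n)$ has kernel $\{\pm I\}$, and its image does not contain $-I$.
So the sign $\epsilon$ of $\lambda$ is constant on $\Omega$, and locally $U$ can be chosen smoothly.
Put $\mu=|\lambda|^{1/2}$.
This function is continuous on $M$, smooth on $\Omega$ and zero on $\partial\Omega$.
By Lemma \ref{Codazzi} with $B=\mu U$, the tensor
$$\Theta(X,Y,Z):=X(\mu)\langle UY,Z\rangle+\mu\langle(\nabla_XU)Y,Z\rangle$$
is totally symmetric.
Since $\nabla_XU$ interchanges $E_+$ and $E_-$,
\begin{equation}\label{Theta}
\Theta(X,Y,Z)=\pm X(\mu)\langle Y,Z\rangle\quad\text{for}\ Y,Z\in E_\pm.
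\end{equation}
Comparing $\Theta(X,Y,Y)$ with $\Theta(Y,X,Y)$ for orthonormal $X,Y\in E_\pm$, we see that $d\mu$ vanishes on each eigenspace of dimension at least $2$.
We may assume that $\dim E_-\leq\dim E_+$. There are three cases.

$(1)$ If $\dim E_-=0$, then $\mu$ is constant on $\Omega$.
Hence $\Omega=M$, and $g$ has constant curvature.

$(2)$ If $\dim E_-\geq2$, then $\mu$ is constant and $\Theta=0$ by \eqref{Theta}.
So $E_\pm$ are parallel and the mixed sectional curvatures vanish.
But these curvatures equal $-\lambda\neq0$, a contradiction.

$(3)$ If $\dim E_-=1$, then $E_-$ is spanned by a unit vector field $\xi$, after passing to a double cover of $\Omega$ if necessary.
For $Y\in E_+$ we have $\Theta(X,\xi,Y)=-2\mu\langle\nabla_X\xi,Y\rangle$.
Put $w=1/\mu$, and let a prime denote differentiation along $\xi$.
By \eqref{Theta},
$$\nabla_\xi\xi=0,\qquad\nabla_X\xi=\kappa X\ \text{for}\ X\in E_+,\qquad\text{where}\ \kappa=\frac{w'}{2w}.$$
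The Riccati equation $\kappa'+\kappa^2=\epsilon\mu^2$ becomes
$$2ww''-(w')^2=4\epsilon.$$
The function $\mu$ attains its maximum over $\Omega$, and there $w'=0$ and $w''\geq0$.
Hence $\epsilon=1$.
Differentiating the equation gives $w'''=0$.
So along each integral curve of $\xi$, the function $w$ is a quadratic polynomial with $w''>0$.

These curves are geodesics of $M$ along which $\mu$ cannot reach $0$ in finite time, so the flow of $\xi$ is complete.
Its Jacobian at time $t$ is $(w(t)/w(0))^{(n-1)/2}$, which tends to infinity at every point as $t\to\infty$.
But the integral of the Jacobian is the finite volume of $\Omega$, or of its double cover.
This contradicts Fatou's lemma.
\end{proof}

\end{document}
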